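\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\Ed}{\mathbb{E}^d}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lmax}{\lambda_{\max}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\logit}{logit}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{hyp}{Assumption}

\title[Sharpness for the contact process]{Sharpness of the phase transition for the contact process in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the contact process on $\Zd$, $d\ge2$, with i.i.d.\ infection rates bounded away from zero and infinity. We prove that in the whole interior of the extinction region, the probability of ever infecting a site $x$ decays exponentially in $\|x\|$ for almost every environment, and the annealed probability of being alive at time $t$ is bounded by a negative power of $t$. There is no restriction on the strength of the disorder. When the law of the rates has connected support, this holds at every point below the critical value. Neither order of decay can be improved in general.
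\end{abstract}

\maketitle

\section{Introduction}

Bezuidenhout and Grimmett~\cite{BG} showed that the phase transition of the contact process on $\Zd$ is sharp: at every rate below the critical value $\lambda_c(\Zd)$, the infection has an exponentially small probability of travelling far or lasting long. We establish here the counterpart of this theorem in a static random environment.

The environment is a family $\lambda=(\lambda_e)_{e\in\Ed}$ of i.i.d.\ rates indexed by the edges of $\Zd$. Their common law $\nu_0$ has compact support in $(0,+\infty)$, with extreme points $\lmin\le\lmax$, and we set $\nu=\nu_0^{\otimes\Ed}$. Given $\lambda$, the process $(\xi^0_t)_{t\ge0}$ starts from $\{0\}$, and
\begin{itemize}
\item each infected site recovers at rate $1$,
\item each infected site transmits the infection along an incident edge $e$ at rate $\lambda_e$.
\end{itemize}
We write $\P_\lambda$ for the quenched law and $\P=\int\P_\lambda\,d\nu(\lambda)$ for the annealed law. The lifetime is $\tau$, the hitting time of $x$ is $t(x)$, and $H_\infty=\{x:t(x)<+\infty\}$. The process dies out if $\P(\tau=+\infty)=0$. Finally, $\|\cdot\|$ is the supremum norm, $B_r^x=\{y\in\Zd:\|y-x\|\le r\}$ and $B_r=B_r^0$.

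When $\lmin>\lambda_c(\Zd)$, Garet and Marchand proved a shape theorem~\cite{GM1} and exponential bounds for the probability that $t(x)$ is abnormally small or large~\cite{GM2}. Their hypothesis allows a comparison with a homogeneous process. On the side of extinction, such a comparison is available when $\lmax<\lambda_c(\Zd)$. We are interested in the general case, where the rates may lie on both sides of $\lambda_c(\Zd)$. Our only requirement is that the law lies in the interior of the extinction region, in the following sense.

\begin{hyp}[S]
For some $\epsilon_0\in(0,1)$, the process dies out when the rates are distributed as $(1+\epsilon_0)X$, where $X$ has law $(1-\epsilon_0)\nu_0+\epsilon_0\delta_{\lmax}$.
\end{hyp}

The main result is the exponential decay in space.

\begin{theorem}\label{space}
Let $d\ge2$ and assume $(S)$. For every $\zeta\in(0,1)$, there exist $A,B>0$ such that
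$$\forall L\ge1\qquad \nu\left(\lambda:\ \P_\lambda(H_\infty\not\subset B_L)>e^{-BL}\right)\le A\exp(-L^\zeta).$$
In particular, for $\nu$-almost every $\lambda$ there is $A(\lambda)<+\infty$ such that
$$\forall x\in\Zd\qquad \P_\lambda(t(x)<+\infty)\le A(\lambda)e^{-B\|x\|}.$$
\end{theorem}

The decay in time cannot be exponential in general, because rare favourable regions hold the infection for a long time. We obtain the right order.

\begin{theorem}\label{time}
Let $d\ge2$ and assume $(S)$. There exist $A,\kappa>0$ such that
$$\forall t\ge1\qquad \P(\tau>t)\le At^{-\kappa}.$$
\end{theorem}

To express this with a critical value, multiply all the rates by $\beta>0$, and let $\beta_c(\nu_0)$ be the threshold for survival.

\begin{coro}\label{critical}
Let $d\ge2$.
\begin{itemize}
\item If the support of $\nu_0$ is an interval, the conclusions of Theorems~\ref{space} and~\ref{time} hold for every $\beta<\beta_c(\nu_0)$.
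\item For an arbitrary $\nu_0$, set $\mu_p=(1-p)\nu_0+p\delta_{\lmax}$. For all but countably many $p\in[0,1]$, they hold for the law $\mu_p$ and every $\beta<\beta_c(\mu_p)$.
\end{itemize}
\end{coro}

The second item covers two-valued environments. We do not prove that the countable exceptional set is empty, and we do not treat $d=1$ or vanishing rates.

One step of the proof is valid in every environment and may be useful elsewhere. It says that a medium which is easy to cross becomes, after a small increase of the rates, a medium in which the infection persists.

\begin{theorem}\label{trap}
Fix $0<\lmin\le\lmax$ and $\epsilon>0$. Let $\Gamma$ be large enough, let $(\log\Gamma)^6\le\log L\le(\log\Gamma)^7$, and let $\lambda\in[\lmin,\lmax]^{\Ed}$. Suppose that for some $x,y\in B_{2L}$ with $\|x-y\|\ge L$ and some $t\le e^\Gamma$, the process restricted to $B_{2L}$ and started from $x$ occupies $y$ at time $t$ with probability at least $e^{-\Gamma}$. Then, in the environment $(1+\epsilon)\lambda$, the process restricted to $B_{2L}$ and started from $B_{2L}$ is alive at time $e^{\Gamma^2}$ with probability at least $1/2$.
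\end{theorem}

The picture given by Theorems~\ref{space} and~\ref{time}, with short-range correlations in space and power laws in time, is called a Griffiths phase. Physicists have expected it to extend up to the critical point since the work of Noest~\cite{Noest}; see the review~\cite{Vojta}. The rigorous study of the model goes back to Bramson, Durrett and Schonmann~\cite{BDS}. Klein~\cite{Klein} proved extinction and decay by a multiscale analysis, in a perturbative regime where large rates are rare. Durrett~\cite{Durrett} gives polynomial lower bounds on survival times for diluted models. We know of no published decay estimate that reaches the critical point.

The classical proofs of sharpness~\cite{Men,AB,BG}, like the recent one for additive particle systems~\cite{CS}, rely on translation invariance and show that the space-time cluster has finite mean size. Here the quenched law is not invariant, and the annealed mean lifetime can be infinite although the process dies out.

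Our proof has three parts. We first show that fast propagation, or too many long-lived regions, would force survival after a small sprinkling. From this we deduce that only finitely many sites, infected at time $0$, ever transmit the infection to the origin. A decision tree argument then shows that the number of these sites has an exponential tail, and both theorems follow.

Several tools are borrowed. The use of a ghost field with the OSSS inequality is due to Hutchcroft~\cite{Hut}, after Duminil-Copin, Raoufi and Tassion~\cite{DRT}. The multiscale steps are of the kind used by Klein. Making influences small by translating an event is an idea found in~\cite{DKT}, and van den Berg~\cite{vdB} applied Talagrand's inequality to the contact process through a discretization. Inequality~\eqref{tau} is a variant of Maurey's property $(\tau)$~\cite{Maurey}. Lemma~\ref{mart} is close in spirit to the comparison method of Vanneuville~\cite{Van}, and the gluing of paths through a bound on a derivative goes back to~\cite{AKN}.

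Section~2 contains the notation and the general tools. In Section~3 we derive the main results from two estimates, which are proved in Section~4. That section uses Theorem~\ref{trap}, proved in Section~5, and a lemma on returns to a site, proved in Section~6. Section~7 discusses the optimality of the bounds.

\section{Preliminaries}

\subsection{Definition of the model}

We use the graphical construction. Each edge carries a Poisson process of arrows, usable in both directions, and each site carries a Poisson process of deaths. For $v\ge0$, we denote by $\P_{\lambda,v}$ the law under which their intensities are $e^v\lambda_e$ and $e^{-v}$. Up to a linear time change, this is the contact process in the environment $e^{2v}\lambda$.

A path moves forward in time, avoids the deaths and may jump along the arrows. At a jump time it visits both ends of the arrow. We write $(x,s)\to(y,t)$ if a path joins these points. For a finite $\Lambda\subset\Zd$, let $\xi^{U,\Lambda}_t$ be the set reached at time $t$ from $(U\cap\Lambda)\times\{0\}$ by paths in $\Lambda$, and let
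$$p_t^{\Lambda,v}(x,y)=\P_{\lambda,v}(y\in\xi^{x,\Lambda}_t),\quad G^\Lambda(x,y)=\int_0^\infty p^{\Lambda,v}_t(x,y)\,dt,\quad \chi^\Lambda(x)=\sum_yG^\Lambda(x,y).$$
We drop indices when there is no ambiguity. Time reversal, the Markov property and a time change give
\begin{gather}
p_t(x,y)=p_t(y,x),\qquad p_{s+t}(x,z)\ge p_s(x,y)p_t(y,z),\label{sym}\\
\forall w\ge0\quad\forall t'\in[t,e^wt]\qquad p^{v+w}_{t'}(x,y)\ge p^v_t(x,y).\label{dilate}
\end{gather}
By counting paths, for $v\le1$,
\begin{equation}\label{speed}
\P_{\lambda,v}\big((x,0)\text{ reaches distance $R$ from $x$ by time }s\big)\le(Cs/R)^R.
\end{equation}

For $\Gamma\ge1$ and a given parameter $v$, we use two notions.
\begin{itemize}
\item Two sites $x,y$ are \emph{$\Gamma$-linked in $\Lambda$} if $p^\Lambda_t(x,y)\ge e^{-\Gamma}$ for some $t\le e^\Gamma$. By~\eqref{sym}, this relation is symmetric, and a $\Gamma$-link followed by a $\Gamma'$-link is a $(\Gamma+\Gamma')$-link.
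\item The set $\Lambda$ is a \emph{$\Gamma$-trap} if $\P_{\lambda,v}(\xi^{\Lambda,\Lambda}_{e^\Gamma}\ne\varnothing)\ge1/2$.
\end{itemize}
If $\Lambda$ is not a $\Gamma$-trap, the Markov property gives
\begin{equation}\label{notrap}
\forall t\ge0\qquad p^\Lambda_t(x,y)\le2^{-\lfloor te^{-\Gamma}\rfloor}.
\end{equation}

\subsection{Sprinkling}

Assume $(S)$, and fix $\epsilon>0$ with $e^{21\epsilon}\le1+\epsilon_0$. Round each rate up to the next value of the form $\lmax e^{-j\epsilon}$, $j\in\mathbb N$. By monotonicity, it suffices to prove Theorems~\ref{space} and~\ref{time} for the rounded law. It has finite support, and we still call it $\nu_0$. Let $\nu^u$ be the product measure with marginal $e^{-u}\nu_0+(1-e^{-u})\delta_{\lmax}$, and let $\P^{u,v}=\int\P_{\lambda,v}\,d\nu^u(\lambda)$. The choice of $\epsilon$ ensures that
\begin{equation}\label{ext}
\text{the process dies out under $\P^{u,v}$ for all }u,v\in[0,10\epsilon].
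\end{equation}
All parameters stay in this range. The positive constants $c,C$ may change from line to line. They depend only on $d$, $\nu_0$ and $\epsilon$. In Sections~5 and~6, where~\eqref{ext} is not used, they depend only on $d$, $\lmin$, $\lmax$ and $\epsilon$.

\subsection{Previous results}

If $f$ is a function of independent coordinates, we set
$$V_i(f)=\E[\Var(f\mid\text{all coordinates except the $i$-th})].$$
Let $\varphi$ be an increasing local function of the environment with values in $[0,1]$, and let $\lambda^e$ be $\lambda$ with the rate of $e$ raised to $\lmax$. Differentiating gives
\begin{equation}\label{derivu}
\frac d{du}\int\varphi\,d\nu^u=\sum_e\int(\varphi(\lambda^e)-\varphi(\lambda))\,d\nu^u\ge\sum_eV_e(\varphi).
\end{equation}

A function of the Poisson points is increasing if it increases with the arrows and decreases with the deaths. A point is \emph{pivotal} if removing it changes the function.

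\begin{prop}[Russo's formula and Poincar\'e's inequality, see~\cite{LP}]\label{russo}
Let $f$ be an increasing $\{0,1\}$-valued function of the points in a bounded region. Then $\frac d{dv}\E_{\lambda,v}f$ is the mean number of pivotal points. If $W$ is a part of the region and $q_W$ is the conditional mean of $f$ given the points outside $W$, then $\E_{\lambda,v}[q_W(1-q_W)]$ is at most the mean number of pivotal points in $W$.
\end{prop}

\begin{prop}[Talagrand~\cite{Tal}]\label{tal}
Let $f$ be a $\{0,1\}$-valued function of countably many independent fair bits, and let $\Inf_i$ be the probability that flipping bit $i$ changes $f$. Then $\sum_i\Inf_i\ge c\Var(f)\log(1/\sup_i\Inf_i)$, with a universal $c>0$.
\end{prop}

\begin{prop}[Two-function OSSS inequality~\cite{OSSS}]\label{osss}
Let $f,g$ be $\{0,1\}$-valued functions of finitely many independent coordinates. If $f$ is computed by a decision tree that reads coordinate $i$ with probability $\delta_i$, then $\Cov(f,g)\le\sum_i\delta_iV_i(g)$.
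\end{prop}

For increasing events, van den Berg and Kesten~\cite{BK} proved their inequality in the form $P(\bigcup_iA_i\circ B_i)\le(P\otimes P)(\bigcup_iA_i\times B_i)$. Discretize time, cut a path at a visit to a set $Z$, and reverse its second part. This gives the following statement.

\begin{prop}\label{bk}
Let $x,y\in\Lambda$ and $Z\subset\Lambda$. Let $X$ and $Y$ be the sets of sites of $Z$ infected during $[0,t]$ by two independent processes in $\Lambda$, started from $x$ and from $y$. The probability that $(x,0)\to(y,t)$ by a path in $\Lambda$ visiting $Z$ is at most the probability that $X\cap Y\ne\varnothing$.
\end{prop}

We will also use Harris' inequality, Mecke's formula, and the theorem of Liggett, Schonmann and Stacey~\cite{LSS}. The latter says that a field of bits with a dependency graph of bounded degree dominates a product measure of density close to $1$, provided that its marginals are close enough to $1$.

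\subsection{An abstract threshold lemma}

We write $\logit p=\log\frac p{1-p}$.

\begin{lemma}\label{threshold}
Let $(\mu_w)_{w\in[w_0,w_1]}$ be product measures, invariant under a shift $S$ that permutes the coordinates and has no finite orbit. Let $(\A_r)_{r\ge0}$ be a monotone sequence of events such that $S^i\A_r$ lies between $\A_{r-i}$ and $\A_{r+i}$ for $0\le i\le r$. Set $P_r(w)=\mu_w(\A_r)$. Let $H\ge1$, let $R$ be an integer larger than a universal constant, and assume that for all $r\in[R,2R]$ and all $w$, with $V_i=V_i(1_{\A_r})$,
\begin{equation}\label{hypthr}
P_r'\ge\sum_iV_i\quad\text{and}\quad P_r'\ge\frac1HP_r(1-P_r)\log\frac1{4\sup_iV_i}.
\end{equation}
Then, for some $r\in[R,2R]$,
$$\logit P_r(w_1)\ge\logit P_r(w_0)+\frac{(w_1-w_0)\log R}{10H}.$$
\end{lemma}

\begin{proof}
Let $j=\lfloor\sqrt R\rfloor$ and $\Delta_r=|P_{r+j}-P_{r-j}|$. We have $\sum_{r=R}^{2R}\Delta_r\le2j$ for each $w$. So there is an $r$ such that $\Delta_r\le4/\sqrt R$ on at least half of $[w_0,w_1]$. Consider such a value of $w$. Shifting $\A_r$ by at most $j$ steps modifies it on a set of probability at most $\Delta_r$, so it modifies each $V_i$ by at most $\Delta_r$. Averaging over these shifts gives $\sup_iV_i\le P'_r/j+4/\sqrt R$. Hence either $P_r'\ge R^{1/4}$, or $\sup_iV_i\le6R^{-1/4}$. In both cases, $(\logit P_r)'\ge(\log R)/(5H)$.
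\end{proof}

To check~\eqref{hypthr}, we will encode each coordinate by fair bits and apply Proposition~\ref{tal}, with two observations. First, a bit that encodes coordinate $i$ has influence at most $4V_i$, since the configurations before and after the flip have the same law and agree outside $i$. Second, for the indicator of $[1-q,1]$ evaluated at a uniform variable, the influences of the binary digits sum to at most
\begin{equation}\label{digits}
\sum_{j\ge1}\min(2q,2^{1-j})\le Cq\log(2/q).
\end{equation}

\section{Decay in space and in time}

Say that a site $z$ is \emph{$(\ell,\Gamma)$-fast} if, with $\P_{\lambda,\epsilon}$-probability at least $e^{-\Gamma}$, a path from $(z,0)$ reaches distance $\ell$ from $z$ by time $e^\Gamma$. We set
$$\ell(\Gamma)=\min\left\{\ell\ge1:\ \nu^\epsilon(0\text{ is $(\ell,\Gamma)$-fast})<\exp(-(\log\Gamma)^8)\right\}.$$
This function is finite by~\eqref{speed}, and it is non-decreasing. Following a straight line shows that $\ell(\Gamma)\ge c\Gamma$. We also set $\Gamma^+=\Gamma(\log\Gamma)^{21}$. Extinction enters the proof only through the next two estimates.

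\begin{prop}\label{slow}
For $\Gamma$ large, $\ell(\Gamma)\le\exp((\log\Gamma)^7)$.
\end{prop}

\begin{prop}\label{rare}
There is $\delta\in(0,1)$ such that for $\Gamma$ large, if $\ell(\Gamma^+)\le\ell(\Gamma)^{1+\delta}$, then
$$\nu^\epsilon\left(B_{2\ell(\Gamma^+)}\text{ is a $(\Gamma^+/10)$-trap for }v=\epsilon\right)\le\ell(\Gamma^+)^{-\delta}.$$
\end{prop}

We admit them in this section. We first show that the quenched mean size of the cluster is finite. We then prove Theorem~\ref{time}, and finally use it to prove Theorem~\ref{space}.

\subsection{Good sites}

For a site $z$ and $B=B^z_\ell$, let
$$g_\ell(z)=\sum_{y\in B,\ y'\notin B,\ y\sim y'}e^v\lambda_{\{y,y'\}}G^B(z,y).$$
We say that $z$ is \emph{$(\ell,\gamma)$-good} if $g_\ell(z)\le e^{-\gamma}$, and bad otherwise. Let $\varphi(y)$ be the probability that $(y,0)$ ever reaches a given set $W$ within a given set $\Lambda$, and suppose that $W\cap B=\varnothing$. Cutting a path at its first exit from $B$ and using Mecke's formula, we get
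\begin{equation}\label{exit}
\varphi(z)\le g_\ell(z)\max_{y\in\Lambda,\ \|y-z\|=\ell+1}\varphi(y),\qquad
\chi^\Lambda(z)\le\chi^B(z)+g_\ell(z)\max_{y\in\Lambda}\chi^\Lambda(y).
\end{equation}

\begin{lemma}\label{cross}
Suppose that $B_\ell$ contains an $(\ell,\gamma)$-bad site with probability at most $q$. Let $L\ge\ell$ and $m\ge1$ be integers. Outside a set of environments of probability at most $(C(L/\ell)^dq)^m$, for all $z\in B_L$ and $T\ge1$,
$$\P_{\lambda,v}\big((z,0)\text{ reaches distance $L$ by time }T\big)\le(CL^dT)^m\exp\Big(-\gamma\Big(\frac L{\ell+1}-Cm\Big)\Big).$$
\end{lemma}

\begin{proof}
Cover $B_{2L}$ by $C(L/\ell)^d$ translates of $B_\ell$. Translates whose centres are more than $6\ell$ apart contain bad sites independently. Outside a set of the announced probability, the bad sites of $B_{2L}$ are therefore covered by $m-1$ boxes of radius $7\ell$.

There are then at most $m$ disjoint annuli in $B_L^z$, centred at $z$ and free of bad sites, with total width at least $L-Cm\ell$. Each of them must be crossed by a path that enters it along an arrow before time $T$ and stays in it. These crossings are independent. By Mecke's formula and an iteration of~\eqref{exit}, an annulus of width $w$ is crossed with probability at most $CL^dT\exp(-\gamma\lfloor(w-1)/(\ell+1)\rfloor)$.
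\end{proof}

Fix a large $\Gamma_0$, and set $\Gamma_{n+1}=\Gamma_n^+$ and $\ell_n=\ell(\Gamma_n)$.

\begin{lemma}\label{scales}
Take $u=v=\epsilon$. For every $n$ large enough, $\ell_{n+1}\le\ell_n(\log\Gamma_n)^{30}$ and, with probability at least $1-2\ell_n^{-\delta}$,
\begin{equation}\label{goodn}
\forall z\in B_{\ell_n}\qquad g_{\ell_n}(z)\le e^{-\Gamma_n/2}\quad\text{and}\quad\chi^{B^z_{\ell_n}}(z)\le e^{\Gamma_n/4}.
\end{equation}
\end{lemma}

\begin{proof}
By Proposition~\ref{slow}, $\log\ell_n$ grows at most polynomially in $n$. So there are arbitrarily large $n$ with $\ell_n\le\ell_{n-1}^{1+\delta}$. We prove both assertions for every large $n$ with this property. This is enough: since $\ell_n\ge c\Gamma_n$, the first assertion passes the property on to $n+1$.

By Propositions~\ref{slow} and~\ref{rare}, with probability at least $1-2\ell_n^{-\delta}$, no site of $B_{\ell_n}$ is $(\ell_n,\Gamma_n)$-fast and $B_{2\ell_n}$ is not a $(\Gamma_n/10)$-trap. Let $z\in B_{\ell_n}$ and $B=B^z_{\ell_n}$. Then~\eqref{notrap} gives $G^B(z,y)\le2e^{\Gamma_n/10}$. If $\|y-z\|=\ell_n$, we also have $p^B_t(z,y)\le e^{-\Gamma_n}$ for $t\le e^{\Gamma_n}$, so $G^B(z,y)\le C\Gamma_ne^{-9\Gamma_n/10}$. This gives~\eqref{goodn}.

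Now apply Lemma~\ref{cross} with $L=\lfloor\ell_n(\log\Gamma_n)^{30}\rfloor$, $T=e^{\Gamma_{n+1}}$ and $m=\lceil(\log\Gamma_{n+1})^8\rceil$. The exceptional set has probability less than $e^{-m}$. Outside it, the crossing probability is at most
$$\exp\big(C\Gamma_n(\log\Gamma_n)^{29}-c\Gamma_n(\log\Gamma_n)^{30}\big)<e^{-\Gamma_{n+1}}.$$
Hence $\ell_{n+1}\le L$.
\end{proof}

\subsection{Proof of Theorem~\ref{time}}

Consider the set of sites that can transmit the infection to the origin from time $0$:
$$\Cl=\{y\in\Zd:\ (y,0)\to(0,t)\text{ for some }t\ge0\}.$$

\medskip\noindent\underline{The set $\Cl$ is finite.}
Take $u=v=\epsilon$. By Lemma~\ref{scales} and the Borel--Cantelli lemma, for almost every environment and all large $n$, the bounds in~\eqref{goodn} hold for all $z\in B_{\ell_{n+1}}$. Then~\eqref{exit} gives $\max_y\chi^{B_{\ell_{n+1}}}(y)\le2e^{\Gamma_n/4}$, and in turn
$$\chi^{B_{\ell_{n+1}}}(0)\le\chi^{B_{\ell_n}}(0)+2e^{-\Gamma_n/4}.$$
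So $\chi^{\Zd}(0)<+\infty$. Once infected, the origin stays infected for a mean time at least $1$. Hence $\P_{\lambda,\epsilon}(y\in\Cl)\le G^{\Zd}(y,0)=G^{\Zd}(0,y)$, and $\Cl$ is $\P^{\epsilon,\epsilon}$-almost surely finite.

\medskip\noindent\underline{A differential inequality.}
For $u\le\epsilon$ and $h>0$, let $M_u(h)=1-\E^{u,u}e^{-h|\Cl|}$. Let $\Cl_N$ be defined as $\Cl$, using only the paths in $B_N\times[0,N]$. Mark each site independently with probability $1-e^{-h}$. The coordinates are the marks, the deaths at each site, and, for each edge, the pair formed by its rate and its arrows. Let $f$ be the indicator that $\Cl_N$ contains a marked site, and let $g=1_{\{|\Cl_N|\ge1/h\}}$. Then
$$\Cov(f,g)\ge(1-e^{-1}-M_u(h))\,\E^{u,u}g.$$

To compute $f$, we read all the marks and follow the process started from the marked sites. The coordinates of a site and of its edges are read when the site is found to be infected. By translation invariance, a given site is ever infected with probability at most $M_u(h)$. Since $g$ does not depend on the marks, Proposition~\ref{osss} gives $\Cov(f,g)\le2M_u(h)\sum_iV_i(g)$.

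The variance due to an edge is the sum of the variance due to its rate and of the variance due to its arrows given the rate. So~\eqref{derivu} and Proposition~\ref{russo} give $\sum_iV_i(g)\le\frac d{du}\E^{u,u}g$. We integrate, use that $M_u$ increases with $u$, and let $N\to+\infty$. For $0\le u'<u\le\epsilon$, we obtain
\begin{equation}\label{diff}
M_u(h)\le\frac14\quad\Longrightarrow\quad\P^{u',u'}(|\Cl|\ge1/h)\le\exp\Big(-\frac{u-u'}{6M_u(h)}\Big).
\end{equation}

\medskip\noindent\underline{Exponential tail.}
Fix a small $m_0>0$. As $\Cl$ is finite, $M_\epsilon(h_0)\le m_0$ for some $h_0>0$. Set $u_0=\epsilon$ and
$$m_{i+1}=m_i^2,\qquad h_{i+1}=h_im_i^3,\qquad u_{i+1}=u_i-\sqrt{m_i}.$$
For $m_0$ small, $u_i\ge\epsilon/2$ for all $i$. If $M_{u_i}(h_i)\le m_i$, then~\eqref{diff} gives
$$M_{u_{i+1}}(h_{i+1})\le h_{i+1}/h_i+\exp(-1/(6\sqrt{m_i}))\le m_{i+1}.$$
Since $h_i=h_0(m_i/m_0)^3$, it follows that $M_{\epsilon/2}(h)\le Ch^{1/6}$. By~\eqref{diff}, $|\Cl|$ then has finite mean at $u=\epsilon/4$, so $M_{\epsilon/4}(h)\le Ch$. A last use of~\eqref{diff} gives $\P(|\Cl|\ge n)\le Ce^{-cn}$.

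\medskip\noindent\underline{Conclusion.}
By time reversal, $\xi^0_s$ has the law of $\{y:(y,0)\to(0,s)\}$, which is a subset of $\Cl$. So $\P(|\xi^0_s|\ge n)\le Ce^{-cn}$ for every $s$. Let $t$ be an integer. By Markov's inequality, outside an event of probability $2Ce^{-cn}$, we have $|\xi^0_s|<n$ for at least half of the integers $0\le s<t$. From each such time, the process dies within one time unit with conditional probability at least $e^{-C'n}$. Therefore
$$\P(\tau>t)\le2Ce^{-cn}+\exp(-te^{-C'n}/2).$$
Taking $n=(\log t)/(2C')$ ends the proof.\qed

\subsection{Proof of Theorem~\ref{space}}

We now take $u=v=0$. Theorem~\ref{time} and Markov's inequality give
\begin{equation}\label{traptail}
\nu(B_L\text{ is a $\gamma$-trap})\le CL^de^{-\kappa\gamma}.
\end{equation}
Fix $\zeta\in(0,1)$ and an integer $b>2/(1-\zeta)$. We start from $L_0=\ell_n$ and $\gamma_0=\Gamma_n/2$, and we set
\begin{gather*}
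J_j=(j+j_0)^b,\qquad m_j=\lceil4J_j^\zeta\rceil,\qquad\Pi_j=J_0\cdots J_{j-1},\\
L_{j+1}+1=J_j(L_j+1),\qquad\gamma_{j+1}=\gamma_j(J_j-C_1m_j).
\end{gather*}
The parameters are chosen in the following order. First, $C_1$ is large compared with the constant $C$ of Lemma~\ref{cross}. Next, $j_0$ is such that $\gamma_j\ge\gamma_0\Pi_j/2$ for all $j$. Then $\alpha\ge1$ is such that $C(2J_j)^d\le\exp(\alpha\Pi_j^\zeta/2)$ for all $j$. Finally, $n$ is large.

Let $q_j$ be the probability that $B_{L_j}$ contains an $(L_j,\gamma_j)$-bad site. We claim that
\begin{equation}\label{qj}
q_j\le\exp(-\alpha\Pi_j^\zeta).
\end{equation}
For $j=0$, this follows from Lemma~\ref{scales} and monotonicity. Assume it for $j$, and let $T=4J_j\gamma_je^{\gamma_j}$. Since $\log L_0=o(\gamma_0)$ as $n\to+\infty$, we have $CL_{j+1}^dT\le e^{2\gamma_j}$ for $n$ large, uniformly in $j$.

Suppose that the conclusion of Lemma~\ref{cross} holds with $(\ell,\gamma,L,m)=(L_j,\gamma_j,L_{j+1},m_j)$, and that $B_{2L_{j+1}}$ is not a $\gamma_j$-trap. We use that lemma for the times before $T$, and~\eqref{notrap} for the times after $T$. For $z\in B_{L_{j+1}}$, this gives
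$$g_{L_{j+1}}(z)\le e^{2(m_j+1)\gamma_j}e^{-\gamma_j(J_j-1-Cm_j)}+e^{2\gamma_j-2J_j\gamma_j}\le e^{-\gamma_{j+1}}.$$
With~\eqref{traptail}, we get for $n$ large, uniformly in $j$,
$$q_{j+1}\le\exp(-2\alpha\Pi_{j+1}^\zeta)+\exp(-\kappa\gamma_0\Pi_j/4)\le\exp(-\alpha\Pi_{j+1}^\zeta).$$
This proves~\eqref{qj}.

Let now $L_j\le L<L_{j+1}$. With probability at least $1-\exp(-\alpha\Pi_j^\zeta/2)$, all the sites of $B_L$ are $(L_j,\gamma_j)$-good. In that case, \eqref{exit} gives
$$\P_\lambda(H_\infty\not\subset B_L)\le\exp\Big(-\gamma_j\Big\lfloor\frac{L+1}{L_j+1}\Big\rfloor\Big)\le\exp\Big(-\frac{\gamma_0L}{4(L_0+1)}\Big).$$
As $\Pi_j=L^{1-o(1)}$ and $\zeta<1$ is arbitrary, the first assertion follows. The Borel--Cantelli lemma gives the second one.\qed

\subsection{Proof of Corollary~\ref{critical}}

If the support of $\nu_0$ is an interval, its quantile function $Q$ is continuous and positive on $[0,1]$. Let $\beta<\beta'<\beta_c(\nu_0)$. For $\epsilon_0$ small,
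$$\forall x\in[0,1]\qquad(1+\epsilon_0)\,\beta\,Q\Big(\min\Big(1,\frac x{1-\epsilon_0}\Big)\Big)\le\beta'Q(x).$$
So $(S)$ holds at $\beta$ by stochastic domination.

For the second item, $p\mapsto\beta_c(\mu_p)$ is monotone, hence continuous outside a countable set. At a continuity point, $\beta<\beta_c(\mu_p)$ implies $(1+\epsilon_0)\beta<\beta_c(\mu_{p+\epsilon_0(1-p)})$ for $\epsilon_0$ small, which gives $(S)$.\qed

\section{A criterion for survival}

We prove here Propositions~\ref{slow} and~\ref{rare}. Throughout the section, $\Gamma$ is large,
$$k=(\log\Gamma)^8,\qquad\hat\Gamma=\Gamma(\log\Gamma)^9,\qquad\Theta=\Gamma(\log\Gamma)^{20},$$
and $r,\ell$ are integers such that
\begin{equation}\label{setting}
\sqrt\Gamma\le r<\ell(\Gamma),\qquad r\le\ell\le\exp(2(\log\Gamma)^7).
\end{equation}
A site $z$ is a \emph{relay} if, under $\P_{\lambda,5\epsilon}$, the process restricted to $B^z_\ell$ and started from $z$ is alive at time $e^\Theta$ with probability at least $\ell^{-2d}$. If a box of radius $\ell/2$ is a $\Theta$-trap for some $v\le5\epsilon$, it contains a relay.

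The first lemma turns a rare fast crossing into links between all nearby sites. The second one says that these links and a dense set of relays would make the process survive.

\begin{lemma}\label{links}
With $\nu^{2\epsilon}$-probability at least $1-e^{-k}$, the origin is $\hat\Gamma$-linked in $B_{2r}$ to every site of $B_r$, for the parameter $v=\epsilon$.
\end{lemma}

\begin{lemma}\label{block}
There is $\rho=\rho(d)>0$ such that, for $\Gamma$ large, \eqref{ext} implies
$$\nu^{2\epsilon}(\text{every site of $B_\ell$ is within distance $3r$ of a relay})\le1-\rho.$$
\end{lemma}

We also need two results on a fixed environment, proved in Sections~5 and~6. The first one implies Theorem~\ref{trap}, by a time change and a change of $\epsilon$.

\begin{prop}\label{trapv}
Let $v\le\epsilon$, let $\Gamma$ be large and let $(\log\Gamma)^6\le\log L\le(\log\Gamma)^7$. If two sites at distance at least $L$ are $\Gamma$-linked in $B_{2L}$ for the parameter $v$, then $B_{2L}$ is a $2\Gamma^2$-trap for the parameter $v+3\epsilon$.
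\end{prop}

Given a site $z\in\Lambda$ and an integer $s$, say that a path in $\Lambda$ is \emph{anchored} at $z$ if it visits $z$ during each interval $[n,n+3s]$, $n\in\mathbb Z$, contained in its time span. Let $\alpha(T)$ be the probability that some anchored path spans $[0,T]$. For integers $T,T'$, we have $\alpha(T+T')\le\alpha(T)\alpha(T')$.

\begin{lemma}\label{anchor}
Let $v\le9\epsilon$, let $s$ be a large integer, $|\Lambda|\le s^{3d}$ and $\exp(-\sqrt{\log s})\le a\le1/2$. Suppose that $p^{\Lambda,v}_\sigma(z,z)\ge a$ for all $\sigma\in[s,2s]$. Then there is an integer
$$T\ge s^{1+c/(\log(1/a)\log\log s)}$$
such that, for the parameter $v+\epsilon$, we have $\alpha(T)\ge1/2$ and $p^\Lambda_\sigma(z,z)\ge a^6$ for all $\sigma\in[s,T]$.
\end{lemma}

\subsection{Proof of Propositions~\ref{slow} and~\ref{rare}}

\begin{proof}[Proof of Proposition~\ref{slow}]
Suppose that $\ell(\Gamma)>r=\lfloor\exp((\log\Gamma)^7)\rfloor$, and take $\ell=4r$. By Lemma~\ref{links}, with $\nu^{2\epsilon}$-probability close to $1$, every $x\in B_\ell$ is $\hat\Gamma$-linked to $x+re_1$ in $B^x_{2r}$. Proposition~\ref{trapv}, applied with $\hat\Gamma$, then shows that each $B^x_{2r}$ is a $\Theta$-trap for $v=4\epsilon$. So each of these boxes contains a relay, which contradicts Lemma~\ref{block}.
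\end{proof}

\begin{proof}[Proof of Proposition~\ref{rare}]
Take $r=\ell(\Gamma)-1$ and $\ell=4\ell(\Gamma^+)\le5r^{1+\delta}$. Proposition~\ref{slow} ensures~\eqref{setting}. Let $\A_j$ be the event that $B_j$ contains a relay. If the conclusion fails, then, since $\Gamma^+/10\ge\Theta$,
$$\nu^\epsilon(\A_r)\ge c(r/\ell)^d\ell^{-\delta}\ge r^{-3d\delta}.$$

We apply Lemma~\ref{threshold} to $(\nu^u)_{u\in[\epsilon,2\epsilon]}$, with the shift by $e_1$. The first inequality in~\eqref{hypthr} is~\eqref{derivu}. For the second one, write each rate as a non-decreasing function of a uniform variable. All the atoms have mass at least $c$. So, by~\eqref{digits}, the digits that encode $\lambda_e$ have total influence at most $CV_e$, and Proposition~\ref{tal} gives~\eqref{hypthr} with $H=C$.

We obtain $\logit\nu^{2\epsilon}(\A_{2r})\ge(c-3d\delta)\log r$, with $c$ independent of $\delta$. Cover $B_\ell$ by $Cr^{d\delta}$ boxes of radius $r$. The probability that some site of $B_\ell$ is farther than $3r$ from all relays is at most $Cr^{4d\delta-c}$. For $\delta$ small, this contradicts Lemma~\ref{block}.
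\end{proof}

\subsection{Proof of Lemma~\ref{links}}

\noindent\underline{Each link has a probability that is not too small.}
As $r<\ell(\Gamma)$, the origin is $(r,\Gamma)$-fast with $\nu^\epsilon$-probability at least $e^{-k}$. Let $r'\le r$. When a path first hits the sphere of radius $r'$, the site hit stays infected until the next integer time with probability at least $e^{-1}$. By a union bound over sites and times, a fast origin is $3\Gamma$-linked in $B_r$ to some site of that sphere.

So there is a fixed $y$ with $\|y\|=r'$ which is $3\Gamma$-linked to $0$ with probability at least $e^{-2k}$. By symmetry, we may assume that its first coordinate is $r'$. Reflect in the hyperplane $\{x_1=r'\}$ and use Harris' inequality: $0$ and $2r'e_1$ are $6\Gamma$-linked with probability at least $e^{-4k}$.

Every $x\in B_r$ is reached by $d$ such moves along the axes and at most $d$ unit steps, and neighbours are always $C$-linked. Hence the increasing event $\A=\{0\text{ and }x\text{ are $7d\Gamma$-linked in }B_{2r}\}$ satisfies $\nu^\epsilon(\A)\ge e^{-4dk}$.

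\medskip\noindent\underline{A typical environment is close to $\A$.}
Let $D(\lambda)$ be the least number of rates that must be raised to $\lmax$ to bring $\lambda$ into $\A$. We claim that
\begin{equation}\label{tau}
\nu^\epsilon(\A)\int e^{\epsilon D}\,d\nu^{2\epsilon}\le1.
\end{equation}
For a function $f$ of finitely many rates, set $Qf(\lambda)=\max_{\lambda'}\big(f(\lambda')-\epsilon|\{e:\lambda'_e>\lambda_e\}|\big)$. We prove that $\int e^fd\nu^\epsilon\int e^{-Qf}d\nu^{2\epsilon}\le1$. Taking $f=\log1_\A$ then gives~\eqref{tau}.

For one edge, assume that $\max f=0$. Let $g=\max(f,-\epsilon)$ and $m=\int(1-e^g)d\nu^\epsilon$. We have $Qf\ge g$, $Qf(\lmax)=0$ and $e^{-g}\le1+e^\epsilon(1-e^g)$. The product is thus at most
$$(1-m)\big(e^{-\epsilon}(1+e^\epsilon m)+1-e^{-\epsilon}\big)=1-m^2.$$
For several edges, let $F(\lambda_1)=\log\int e^{f(\lambda_1,\cdot)}d\nu^\epsilon$. The induction hypothesis, applied to $f(\lambda'_1,\cdot)$ and optimized over $\lambda_1'$, gives $\int e^{-Qf(\lambda_1,\cdot)}d\nu^{2\epsilon}\le e^{-QF(\lambda_1)}$. The case of one edge concludes.

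By~\eqref{tau}, $D\le Ck$ with $\nu^{2\epsilon}$-probability at least $1-e^{-2k}$.

\medskip\noindent\underline{Removing the modifications.}
Suppose that $D(\lambda)\le Ck$. In the raised environment, $p_t(0,x)\ge e^{-7d\Gamma}$ for some $t\le e^{7d\Gamma}$. Let $W$ consist of $0$, $x$ and the ends of the raised edges. Join two sites of $W$ if they are $30d\Gamma$-linked in $B_{2r}$ for $\lambda$. The two ends of a raised edge are joined.

Suppose that $0$ and $x$ lie in different components of this graph. Cut a path from $(0,0)$ to $(x,t)$ at its jumps along raised edges. One of the pieces connects two different components, and it uses no raised edge. Conditioning on the arrows of the raised edges, we get $p_t(0,x)\le(Ck(t+1))^2e^{-30d\Gamma}$ in the raised environment, a contradiction.

So $0$ and $x$ are $30d|W|\Gamma$-linked, and $30d|W|\Gamma\le\hat\Gamma$. A union bound over $x\in B_r$ ends the proof.\qed

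\subsection{Proof of Lemma~\ref{block}}

We assume that the inequality fails, and we build an infinite path.

\subsubsection*{Persistence near a relay}
Let $s=\lfloor e^\Theta/3\rfloor$ and $a=\ell^{-7d}$. Let $z$ be a relay and $\sigma\le5s$. In the box $B^z_\ell$, there is a site $y$ with $p_{\sigma/2}(z,y)\ge\ell^{-2d}/|B_\ell|$, so $p_\sigma(z,z)\ge a$ by~\eqref{sym}. Paths anchored at $z$ will be taken in $B^z_\ell$. For $v\ge6\epsilon$, Lemma~\ref{anchor} gives $\alpha(T)\ge1/2$ for some $T\ge se^{30\hat\Gamma}$. Let $t=10s\lceil e^{11\hat\Gamma}\rceil$. By submultiplicativity,
\begin{equation}\label{persist}
\alpha(2t)\ge1-e^{-3\hat\Gamma}.
\end{equation}

\subsubsection*{Gluing}
Let $z,z'$ be relays, possibly equal, with $\|z-z'\|\le7r$. Assume that they are $7\hat\Gamma$-linked in $\Lambda=B^z_{9\ell}$. For $y,y'\in\Lambda$, let $f$ be the indicator that $(y,0)\to(y',t)$ in $\Lambda$. Let $F(y,y')$ be the event that $f=0$, although $[0,t]$ is spanned by a path anchored at $z$ that starts at $y$, and by a path anchored at $z'$ that ends at $y'$.

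Cut $[0,t]$ into windows $[w,w+10s]$. In such a window, let $\sigma_1$ be the first time in $[w,w+3s]$ with $(y,0)\to(z,\sigma_1)$ in $\Lambda$. Let $\sigma_2$ be the last time in $[w+7s,w+10s]$ with $(z',\sigma_2)\to(y',t)$ in $\Lambda$. Both exist on $F(y,y')$. The first one is a stopping time for the points before $w+5s$, and the second one is a backward stopping time for the points after $w+5s$.

Given these times and the points outside $(\sigma_1,\sigma_2)$, we therefore have $(z,\sigma_1)\to(z,w+5s)\to(z',\sigma_2)$ with probability at least $a^2e^{-7\hat\Gamma}\ge e^{-8\hat\Gamma}$. The corresponding conditional variance of $f$ has mean at least $e^{-8\hat\Gamma}\P_{\lambda,v}(F(y,y'))$. Conditioning only on the points outside the window can only increase this mean. Summing over the windows, Proposition~\ref{russo} gives $\frac d{dv}\E_{\lambda,v}f\ge e^{3\hat\Gamma}\P_{\lambda,v}(F(y,y'))$. Hence
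\begin{equation}\label{glue}
\int_{6\epsilon}^{7\epsilon}\P_{\lambda,v}(F(y,y'))\,dv\le e^{-3\hat\Gamma}.
\end{equation}

\subsubsection*{Macroscopic percolation}
Let $z(x)$ be the first relay of $B^x_{3r}$ in lexicographic order, if there is one. Say that $i\in\Zd$ is \emph{regular} if $z(x)$ exists for all $x\in B^{\ell i}_\ell$, and if the conclusion of Lemma~\ref{links} holds around every site of $B^{\ell i}_{4\ell}$. In that case, the gluing estimate applies to $z(x),z(x')$ whenever $x,x'\in B^{\ell i}_\ell$ are equal or neighbours.

Say that the block $(i,n)$ is \emph{open} if $i$ is regular and if, for all such $x,x'$ and all integers $j\in[n\ell,(n+1)\ell]$,
\begin{itemize}
\item some path anchored at $z(x)$ spans $[(j-1)t,(j+1)t]$,
\item no event $F(y,y')$ for the pair $z(x),z(x')$ occurs in the interval $[jt,(j+1)t]$.
\end{itemize}
For each $(x,j)$, choose one such anchored path if possible, and let $\pi(x,j)$ be its point at time $jt$. In an open block, $\pi(x,j)\to\pi(x',j+1)$ for $j<(n+1)\ell$. So $\pi(\ell i,n\ell)\to\pi(\ell i',(n+1)\ell)$ whenever $i'$ is $i$ or one of its neighbours.

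The number of conditions is polynomial in $\ell$. By~\eqref{persist}, \eqref{glue} and Fubini's theorem, there is $v\in[6\epsilon,7\epsilon]$ such that
$$\P^{2\epsilon,v}(0\text{ is regular and $(0,0)$ is not open})\le e^{-2\hat\Gamma}.$$
Say that $i$ is \emph{reliable} if $\P_{\lambda,v}((i,0)\text{ is open})\ge1-e^{-\hat\Gamma}$. For $\Gamma$ large, this has probability at least $1-2\rho$, and it only depends on the rates in $B^{\ell i}_{20\ell}$. Since $d\ge2$, for $\rho$ small there is almost surely an infinite self-avoiding path $i_0,i_1,\dots$ of reliable sites, by~\cite{LSS}.

Fix such an environment. The states of the blocks $(i_m,n)$ have a dependency graph of bounded degree. By~\cite{LSS} again, they dominate a supercritical oriented site percolation in $(m,n)$, with steps $(0,1)$ and $(1,1)$. So an infinite infection path exists with positive probability. Then the process started from some site survives with positive probability, and so does the process started from the origin. This contradicts~\eqref{ext}.\qed

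\section{Fast crossings create traps}

We prove here Proposition~\ref{trapv}. Let $\eta=\Gamma^{-5}$. Two sites $z,z'$ form a \emph{strong pair} in $\Lambda$, with span $R$ and delay $s$, if $\|z-z'\|\ge R$ and $p^\Lambda_s(z,z')\ge\eta$. We first show that a crossing of probability $e^{-10\Gamma}$ produces a strong pair. We then use strong pairs in many disjoint annuli to store the infection.

\subsection{Strong pairs}

\begin{lemma}\label{mart}
Let $v'<v''$, and let $F$ be a bounded increasing function of the points on finitely many sites and edges during $[0,t]$. Suppose that adding a point at time $s$ changes $M_s=\E_{\lambda,v''}[F\mid\text{points up to time }s]$ by at most $b$, for every $s$. Then
$$\forall m\ge0\qquad\P_{\lambda,v'}\Big(F\ge\E_{\lambda,v''}F+\frac{bm}{v''-v'}\Big)\le e^{-m}.$$
\end{lemma}

\begin{proof}
Let $w=v''-v'$ and $\theta=w/b$. Under $\P_{\lambda,v''}$, the martingale $M$ is the compensated sum of its jumps. Under $\P_{\lambda,v'}$, the drift of $e^{\theta M_s}$ is therefore $e^{\theta M_s}$ times a sum, over the sites and edges, of terms
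$$r'(e^{\theta\Delta}-1)-r''\theta\Delta.$$
Here $r',r''$ are the two intensities and $\Delta$ is the possible jump. For an arrow, $r''=e^wr'$ and $0\le\theta\Delta\le w$. For a death, $r''=e^{-w}r'$ and $-w\le\theta\Delta\le0$. In both cases the term is non-positive. So $e^{\theta M}$ is a supermartingale, and Markov's inequality concludes.
\end{proof}

\begin{lemma}\label{pair}
Let $\Gamma$ be large, $R\ge1$, $|\Lambda|\le e^\Gamma$ and $t\le e^\Gamma$. If $\|x-y\|\ge\Gamma^3R$ and $p^{\Lambda,v}_t(x,y)\ge e^{-10\Gamma}$, then, for the parameter $v+1/\Gamma$, there is a strong pair in $\Lambda$ with span $R$ and delay at most $t$.
\end{lemma}

\begin{proof}
Suppose that there is none. All paths are taken in $\Lambda$. Let $v''=v+1/\Gamma$ and $v'\in[v,v+1/(2\Gamma)]$. For $1\le j\le\Gamma^3/2$, split $\Lambda$ into
$$U=\{z:\|z-x\|\le(j-1)R\},\qquad W=\{z:\|z-x\|>jR\},$$
and the shell $S_j$ between them. Let $\omega_U$ and $\omega_W$ be the Poisson points lying entirely in $U$ and in $W$.

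For $z\in W$ and $s\le t$, let $F_{z,s}=\P_{\lambda,v''}((x,0)\to(z,s)\mid\omega_U)$. Its mean is at most $\eta$. A point added to $\omega_U$ at time $\sigma$ matters only if one of its sites is connected from time $\sigma$ to $(z,s)$. Given the past, this has probability at most $2\eta$. Lemma~\ref{mart} with $m=13\Gamma$ gives $F_{z,s}\le C\Gamma^2\eta$ outside an event of $\P_{\lambda,v'}$-probability $e^{-13\Gamma}$.

Moreover, $F_{z,s}\le eF_{z,s'}$ for $s\le s'\le s+1$, because $z$ has no death in $(s,s']$ with probability at least $e^{-1}$. So, outside an event of probability $3e^{-11\Gamma}$,
\begin{equation}\label{low}
\forall z\in W\quad\forall s\le t\qquad F_{z,s}\le C\Gamma^2\eta.
\end{equation}

Fix $\omega_U$ satisfying~\eqref{low}, and let $F=\P_{\lambda,v''}((x,0)\to(y,t)\mid\omega_U,\omega_W)$. We now reveal $\omega_W$ backward in time. The mean of $F$ is $F_{y,t}$. A point added at time $s$ matters only if $(x,0)\to(z,s)$ for one of its sites $z$. Given $\omega_U$ and the later points of $\omega_W$, this connection has probability $F_{z,s}$. A second use of Lemma~\ref{mart} gives $F\le C\Gamma^4\eta\le1/2$ outside an event of probability $e^{-13\Gamma}$.

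Let $P(v')=p^{\Lambda,v'}_t(x,y)\ge e^{-10\Gamma}$, and let $q_j\le F$ be the conditional probability of this connection under $\P_{\lambda,v'}$, given $\omega_U$ and $\omega_W$. We have shown that
$$\E_{\lambda,v'}[q_j(1-q_j)]\ge\tfrac12\big(P(v')-4e^{-11\Gamma}\big)\ge\tfrac14P(v').$$
A point touches at most two shells, so Proposition~\ref{russo} gives $(\log P)'\ge c\Gamma^3$. Integrating over $v'$, we find $P(v+1/(2\Gamma))\ge e^{c\Gamma^2-10\Gamma}>1$, which is absurd.
\end{proof}

\subsection{Proof of Proposition~\ref{trapv}}

Let $\Lambda=B_{2L}$.

\medskip\noindent\underline{Choice of a scale.}
Let $b$ be a constant to be fixed later, let $n=\lceil(\log\Gamma)^4\rceil$, and for $0\le i\le n$ let
$$R_i=\Gamma^{bi}\sqrt L,\qquad v_i=v+(n+1-i)/\Gamma\le v+\epsilon.$$
Let $s_i$ be the least delay of a strong pair in $\Lambda$ with span $R_i$, for the parameter $v_i$. This sequence is non-decreasing. Since $\Gamma^3R_n\le L$, Lemma~\ref{pair} gives $s_n\le e^\Gamma$. By~\eqref{speed}, $s_0\ge c\sqrt L$.

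Let $\gamma=c_1/(\log\Gamma)^2$, where $c_1$ is a small constant. As $(1+\gamma)^n>\Gamma$, there is $i<n$ with $s_{i+1}\le s_i^{1+\gamma}$. We set $t=s_{i+1}$, and we fix $x,y\in\Lambda$ with $\|x-y\|\ge R_{i+1}$ and $p^{\Lambda,v_{i+1}}_t(x,y)\ge\eta$.

\medskip\noindent\underline{Storage sites.}
Let $K=\lfloor\Gamma^{b-4}\rfloor$. For $1\le j\le K$, consider the annulus
$$\Lambda_j=\{z\in\Lambda:\ 2(j-1)\Gamma^3R_i<\|z-x\|\le2j\Gamma^3R_i\}.$$
Let $Z_j$ be the set of sites that belong to a strong pair in $\Lambda_j$ with span $R_i$ and delay at most $t$, for the parameter $v_i$.

Apply Lemma~\ref{pair} in $\Lambda_j\setminus Z_j$. For the parameter $v_{i+1}$, two sites on opposite sides of the annulus are connected in this set, with a given delay at most $t$, with probability less than $e^{-10\Gamma}$. By Mecke's formula for the entrance and exit arrows, the annulus is crossed before time $t$ without a visit to $Z_j$ with probability at most $(C|\Lambda|t)^2e^{-10\Gamma}\le\eta/2$. Thus
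\begin{equation}\label{via}
\P_{\lambda,v_{i+1}}\big((x,0)\to(y,t)\text{ by a path in $\Lambda$ visiting }Z_j\big)\ge\eta/2.
\end{equation}

Let $z\in Z_j$. By~\eqref{sym}, $p^{\Lambda_j,v_i}_{2s}(z,z)\ge\eta^2$ for some $s\in[s_i,t]$. By~\eqref{dilate}, the same bound holds for the parameter $v+2\epsilon$ and all delays in $[2s,2e^\epsilon s]$. Every number in $[s',2s']$, where $s'=\lceil2s\lceil1/\epsilon\rceil\rceil$, is a sum of at most $C$ such delays.

So Lemma~\ref{anchor} applies in $\Lambda_j$, with $s'$ and $a=\Gamma^{-C}$. Since $\log\log s'\le2\log\Gamma$, it gives $T\ge s_i^{1+2\gamma}\ge ts_i^\gamma$ if $c_1$ is small. Note that $s_i^\gamma\ge\exp(c(\log\Gamma)^4)$ exceeds any fixed power of $\Gamma$. From now on the parameter is $v+3\epsilon$. With $t_1=Ct\ge t$, we have shown that
\begin{equation}\label{store}
\forall z\in Z_j\quad\forall\sigma\in[t_1,3Kt_1]\qquad p^{\Lambda_j}_\sigma(z,z)\ge a^6.
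\end{equation}

\medskip\noindent\underline{Storing the infection in one annulus.}
Let $1\le j,m\le K$ and $\sigma_m=4mt_1$. Let $X$ be the set of sites of $Z_j$ infected from $(x,0)$ in $\Lambda$ during $[0,t]$. Let $X'$ be the set of sites reached at time $t+\sigma_m/2$ by the paths in $\Lambda$ from $(x,0)$ that stay in $\Lambda_j$ after time $t$. For a fixed $W\subset Z_j$, the strong Markov property at the hitting time of $W$ and~\eqref{store} give
$$\P(X'\cap W\ne\varnothing)\ge a^6\,\P(X\cap W\ne\varnothing),$$
where probabilities are quenched. Define $Y$ and $Y'$ in the same way from $y$, in an independent construction. We use the last inequality twice, then Proposition~\ref{bk} and~\eqref{via}. This shows that $X'\cap Y'\ne\varnothing$ with probability at least $a^{12}\eta/2$.

Now reverse time in the second construction, and append a path from $y$ to $x$ of duration $t$. With probability at least $\theta=a^{12}\eta^2/2$, there is thus a path in $\Lambda$ from $(x,0)$ to $(x,3t+\sigma_m)$ that stays in $\Lambda_j$ during $[t,t+\sigma_m]$. In other words, if we set for $U\subset\Lambda$
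$$\psi(U)=\P(x\in\xi^{U,\Lambda}_{2t}),\qquad\Psi_{j,m}(U)=\E\,\psi(\xi^{U,\Lambda_j}_{\sigma_m}),$$
then $\E\,\Psi_{j,m}(\xi^{x,\Lambda}_t)\ge\theta$. Here $\theta\ge\Gamma^{-C}$ with $C$ independent of $b$. We fix $b$ such that $\theta^3K\ge\Gamma^3$.

\medskip\noindent\underline{Regeneration.}
Say that $U$ is \emph{fertile} if $K^{-2}\sum_{j,m}\Psi_{j,m}(U)\ge\theta/2$. This property is increasing, and $\xi^{x,\Lambda}_t$ is fertile with probability at least $\theta/2$. In particular $\Lambda$ is fertile, while $\varnothing$ is not.

Start from a fertile set $U$. For at least $\theta K/4$ values of $m$, we have $\sum_j\Psi_{j,m}(U)\ge\theta K/4$. Fix such an $m$. The variables $\psi(\xi^{U,\Lambda_j}_{\sigma_m})$, $1\le j\le K$, are independent, and their probabilities of being at least $\theta/8$ sum to at least $\theta K/8$. So $\psi(\xi^{U,\Lambda}_{\sigma_m})\ge\theta/8$ with probability at least $1-e^{-\theta K/8}$.

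On this event, given the past at time $\sigma_m$, the set $\xi^{U,\Lambda}_{\sigma_m+3t}$ is fertile with probability at least $\theta^2/16$. As $\sigma_{m+1}\ge\sigma_m+3t$, the probability that none of these sets is fertile is at most
$$Ke^{-\theta K/8}+(1-\theta^2/16)^{\theta K/4}\le e^{-c\Gamma^3}.$$
Each return to a fertile set takes at least one time unit. By the strong Markov property, the process started from $\Lambda$ is alive at time $e^{2\Gamma^2}$ with probability at least $1/2$.\qed

\section{Anchored paths}

It remains to prove Lemma~\ref{anchor}. We show that $\alpha(T)\ge1/2$ gives a lower bound on $\alpha(4T)$. A very small increase of $v$ then restores the value $1/2$ at time $2T$, and we iterate.

\subsection{Concatenation}

We claim that, for every parameter at least $v$, every integer $T\ge3s$ and every $\sigma\in[s,T]$,
\begin{equation}\label{concat}
\P\big(\text{an anchored path joins $(z,0)$ to }(z,\sigma)\big)\ge a^5\alpha(T).
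\end{equation}
Paths of duration at most $2s$ are anchored, and two anchored paths that meet at $z$ concatenate to an anchored path. So the left-hand side is at least $a^2$ for $\sigma\in[s,4s]$, and at least $a^3$ for $\sigma\in[s,5s]$.

Let $\sigma>5s$. Consider the last time in $[s,4s]$ at which $z$ starts an anchored path that lasts until time $s+T$. It exists with probability at least $\alpha(T)$, and it is a backward stopping time. So $(z,0)$ starts an anchored path of duration $T$ with probability at least $a^2\alpha(T)$.

Such a path visits $z$ during $[\sigma-5s,\sigma-s]$. We apply the strong Markov property at the first time in this interval at which an anchored path from $(z,0)$ reaches $z$. This proves~\eqref{concat}.

\subsection{A threshold inequality in continuous time}

Let $r\le s^3$, let $\A_r$ be the event that an anchored path spans $[-r,r]$, and let $f=1_{\A_r}$. We cut time into slots of length $h$, where $1/h$ is a large fixed integer. A \emph{cell} is a site or an edge of $\Lambda$ during one slot. With the cells as coordinates, we show that
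\begin{equation}\label{kkl}
\text{if $a^{24}\le\P(\A_r)\le1/2$, then~\eqref{hypthr} holds with }H=C\log\log s.
\end{equation}
The first inequality in~\eqref{hypthr} follows from Proposition~\ref{russo}.

For the second one, we encode a cell by the number $N$ of its points, written as a non-decreasing function of a uniform variable, and by an infinite sequence of uniform positions in the slot, of which the first $N$ are used. The bits are the binary digits of all these variables.

Call two points adjacent if they lie in the same slot and involve a common site. A \emph{group} is a connected component for this relation. Let $m^*\ge1$ be the size of the largest group during $[-r,r]$, and let $N_{\rm piv}$ be the number of pivotal points.

\medskip\noindent\underline{Digits of a count.}
Given all the other variables, $f$ is monotone in $N$. Suppose that it changes between $N=n-1$ and $N=n$. By~\eqref{digits} with $q=\P(N\ge n)$, the digits have total influence at most $C\,\P(N=n)\,n\log(2n)$. Here we use that the mean of $N$ is bounded above and below. The points of a cell are exchangeable and belong to the same group. Summing over $n$ and over the cells, the digits of the counts have total influence at most $C\,\E[N_{\rm piv}\log(2m^*)]$.

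\medskip\noindent\underline{Digits of a position.}
Given the counts, $f$ and the set of pivotal points only depend on the order of the points within each group. Suppose that flipping the $j$-th digit of a position changes $f$. Then the point is pivotal in one of the two configurations. In both of them, it lies within $h2^{-j}$ of another point of its group.

Given the counts, the orders are independent of the unordered sets of times of the groups. In a group of size $m$, two times are that close with probability at most $m^22^{-j}$. So the digits of the positions have total influence at most
$$2\,\E\Big[N_{\rm piv}\sum_{j\ge1}\min\big(1,(m^*)^22^{-j}\big)\Big]\le C\,\E[N_{\rm piv}\log(2m^*)].$$

\medskip
For $h$ small, a group is dominated by a subcritical branching process with Poisson offspring. As at most $s^C$ cells are involved, $\P(m^*>(\log s)^2)\le s^Ce^{-c(\log s)^2}$. By the Cauchy--Schwarz inequality, the total influence of all the bits is at most $C\,\E[N_{\rm piv}]\log\log s+1/s$. The last term can be absorbed, because $\E[N_{\rm piv}]\ge\Var(f)\ge a^{24}/2\ge1/s$. Propositions~\ref{russo} and~\ref{tal} now give~\eqref{kkl}.

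\subsection{Proof of Lemma~\ref{anchor}}

Let $w=C_2\log(1/a)\log\log s/\log s$, with $C_2$ a large constant. Let $T\in[6s,6s^2]$ be an integer, and suppose that $\alpha(4T)\ge a^{24}$ for some parameter $v'\ge v$. We claim that $\alpha(2T)\ge1/2$ for the parameter $v'+w$.

If not, then $a^{24}\le\P(\A_r)<1/2$ for all $r\in[T,2T]$ and all parameters in $[v',v'+w]$. By~\eqref{kkl}, Lemma~\ref{threshold} applies with the time shift by $1$. So some $\logit\P(\A_r)$ increases by at least $cC_2\log(1/a)$ over this interval. This is impossible for $C_2$ large, and the claim follows.

By~\eqref{concat}, we then have $\alpha(8T)\ge(a^5/2)^4\ge a^{24}$ for the parameter $v'+w$. So the argument can be repeated with $2T$ in place of $T$. It starts at $T=6s$ and $v'=v$, since $24$ successive returns of duration $s$ give $\alpha(24s)\ge a^{24}$.

After $n=\lfloor\epsilon/w\rfloor$ steps, we get $\alpha(T)\ge1/2$ for $T=6s2^n\le6s^2$ and the parameter $v+\epsilon$. This $T$ has the announced size, and~\eqref{concat} gives the bound on $p_\sigma(z,z)$.\qed

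\section{About the order of the decay}

The infection can follow a shortest path to $x$, so in every environment
$$\P_\lambda(t(x)<+\infty)\ge\Big(\frac{\lmin}{1+\lmin}\Big)^{\|x\|_1}.$$
The quenched exponential order in Theorem~\ref{space} is therefore optimal. After integration over the environment, that theorem gives $\P(t(x)<+\infty)\le A\exp(-\|x\|^\zeta)$ for every $\zeta<1$. We have not obtained $\zeta=1$ in this annealed bound.

Suppose now that $\lmax>\lambda_c(\Zd)$, and fix $\lambda'\in(\lambda_c(\Zd),\lmax)$. With probability at least $e^{-Cn^d}$, all the rates in $B_n$ exceed $\lambda'$ and the process started from the origin fills $B_n$ at some time. It then survives for a time $e^{cn^d}$ with probability bounded below; see~\cite[Section~I.3]{Lig}. Choosing $n^d$ of order $\log t$ and recalling Theorem~\ref{time}, we obtain under $(S)$
$$\forall t\ge1\qquad ct^{-C}\le\P(\tau>t)\le At^{-\kappa}.$$
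Thus, in the whole part of the interior of the extinction region where some rates are supercritical, the annealed survival probability lies between two powers of time.

\begin{thebibliography}{99}

\bibitem{AB} M.~Aizenman and D.~J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108 (1987).

\bibitem{AKN} M.~Aizenman, H.~Kesten and C.~M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111 (1987).

\bibitem{vdB} J.~van den Berg. Sharpness of the percolation transition in the two-dimensional contact process. \emph{Ann. Appl. Probab.} 21 (2011).

\bibitem{BK} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).

\bibitem{BG} C.~Bezuidenhout and G.~Grimmett. Exponential decay for subcritical contact and percolation processes. \emph{Ann. Probab.} 19 (1991).

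\bibitem{BDS} M.~Bramson, R.~Durrett and R.~H. Schonmann. The contact process in a random environment. \emph{Ann. Probab.} 19 (1991).

\bibitem{CS} C.~Campailla and J.~M. Swart. Equivalence of finite and infinite survival and sharpness of the phase transition for additive particle systems. arXiv:2611.11441.

\bibitem{DKT} H.~Duminil-Copin, G.~Kozma and V.~Tassion. Upper bounds on the percolation correlation length. In \emph{In and Out of Equilibrium 3}, Birkh\"auser, 2021.

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189 (2019).

\bibitem{Durrett} R.~Durrett. Unusual properties of contact processes on percolated graphs. arXiv:2403.18592.

\bibitem{GM1} O.~Garet and R.~Marchand. Asymptotic shape for the contact process in random environment. \emph{Ann. Appl. Probab.} 22 (2012).

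\bibitem{GM2} O.~Garet and R.~Marchand. Large deviations for the contact process in random environment. \emph{Ann. Probab.} 42 (2014).

\bibitem{Hut} T.~Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. \emph{Probab. Math. Phys.} 1 (2020).

\bibitem{Klein} A.~Klein. Extinction of contact and percolation processes in a random environment. \emph{Ann. Probab.} 22 (1994).

\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.

\bibitem{Lig} T.~M. Liggett. \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}. Springer, 1999.

\bibitem{LSS} T.~M. Liggett, R.~H. Schonmann and A.~M. Stacey. Domination by product measures. \emph{Ann. Probab.} 25 (1997).

\bibitem{Maurey} B.~Maurey. Some deviation inequalities. \emph{Geom. Funct. Anal.} 1 (1991).

\bibitem{Men} M.~V. Menshikov. Coincidence of critical points in percolation problems. \emph{Soviet Math. Dokl.} 33 (1986).

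\bibitem{Noest} A.~J. Noest. New universality for spatially disordered cellular automata and directed percolation. \emph{Phys. Rev. Lett.} 57 (1986).

\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm and R.~A. Servedio. Every decision tree has an influential variable. In \emph{Proc. 46th IEEE FOCS}, 2005.

\bibitem{Tal} M.~Talagrand. On Russo's approximate zero-one law. \emph{Ann. Probab.} 22 (1994).

\bibitem{Van} H.~Vanneuville. Exponential decay of the volume for Bernoulli percolation via stochastic comparison. arXiv:2304.12110.

\bibitem{Vojta} T.~Vojta. Rare region effects at classical, quantum and nonequilibrium phase transitions. \emph{J. Phys. A} 39 (2006).

\end{thebibliography}

\end{document}
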